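\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{thmx}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\newtheorem{rmkx}[thmx]{Remark}
\numberwithin{equation}{subsection}
\makeatletter\let\c@equation\c@subsubsection\makeatother

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fA}{\mathfrak{A}}
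\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rmK}{\mathrm{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ov}{\overline}
\newcommand{\til}{\widetilde}
\newcommand{\veps}{\varepsilon}
\newcommand{\rhobar}{\ov{\rho}}
\newcommand{\rbar}{\ov{r}}
\newcommand{\DB}[1]{[\![#1]\!]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cind}{c-Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spec}{Spec}

\title{Derived faithfulness of the patched functor on principal series of $\GL_n$}
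\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\Qp$ be a finite extension with $\zeta_p\notin K$, and let $\rhobar$ be a sum of $n$ mod $p$ characters of $G_K$ with no trivial or cyclotomic ratio. We study the derived functor given by a Taylor--Wiles--Kisin patched module at $\rhobar$ with non-zero ordinary part. We prove that it is injective on $\Ext^*(C,I)$ for every complex $C$ of smooth mod $p$ representations of $\GL_n(K)$ and every principal series $I$ attached to $\rhobar$, as the categorical $p$-adic local Langlands conjecture predicts. The ramification of $K$ is arbitrary. It follows that full faithfulness on these principal series is forced by the other expected properties of the conjectural functor. We also obtain a cohomological criterion for the modularity of an arbitrary Serre weight. The proof recovers classical intertwining operators from a Dirac cohomology of the patched module at an Artin point.
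\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $K/\Qp$ be an extension of degree $d$, and put $G=\GL_n(K)$ and $\rmK=\GL_n(\cO_K)$. Emerton--Gee--Hellmann \cite{EGH} conjecture that a derived category of smooth representations of $G$ embeds fully faithfully into the derived category of coherent sheaves on the Emerton--Gee stack $\cX_n$. On the versal ring at a point $\rhobar$, the functor should be given by the patched module $M_\infty$ of \cite{CEGGPS}. Dotto--Emerton--Gee \cite{DEG} construct such an embedding for $\GL_2(\Qp)$.

For general $n$ and $K$, Lee \cite{Lee} proves a shadow of full faithfulness in degree zero. If $\sigma$ is a sufficiently generic Serre weight, he identifies the Hecke algebra $\cH(\sigma)$ with the ring of functions on the component $\cC_\sigma\subset\cX_{n,\mathrm{red}}$. Over an ordinary point of $\Spec\cH(\sigma)$, the derived fibre of $\cind_\rmK^G\sigma$ is a principal series, and the fibre of $\cC_\sigma$ consists of upper triangular Galois representations with a fixed diagonal. In this paper we treat \emph{all} cohomological degrees over such points, for the patched functor itself.

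To state the results, let $\rhobar=\bigoplus_{i=1}^n\chi_i$ be a sum of characters over a finite field $\F$. Throughout the paper we assume
\begin{equation}\tag{$*$}\label{generic}
\zeta_p\notin K,\qquad \chi_i\chi_j^{-1}\notin\{1,\ov\veps\}\quad\text{for } i\neq j,
\end{equation}
where $\veps$ is the cyclotomic character. Each ordering $w\in S_n$ gives a principal series
\[
I_w=\Ind_{\ov B}^G\psi_w,\qquad \psi_w=\textstyle\bigotimes_{i=1}^n\chi_{w(i)}\ov\veps^{\,i-1}.
\]
Let $p\nmid 2n$ and let $M_\infty$ be the patched $R_\infty[G]$-module at $\rhobar$. We assume that its ordinary part is non-zero, which can always be arranged. Write $\pi(\rbar)=(M_\infty/\fm_{R_\infty})^\vee$ for the associated space of mod $p$ automorphic forms. For a complex $C$ of smooth $\F[G]$-modules, put
\[
\fA_\infty(C)=\RHom_G\bigl(C,(M_\infty/\varpi)^\vee\bigr)^\vee .
\]
This is the derived completed tensor product of $M_\infty/\varpi$ and $C$ over $G$.

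\begin{thmx}[Corollary \ref{cor:patched}]\label{thm:A}
For every $C$, $w$ and $i$, the map
\[
\Ext^i_G(C,I_w)\longrightarrow\Ext^i_{R_\infty/\varpi}\bigl(\fA_\infty(C),\fA_\infty(I_w)\bigr)
\]
is injective. Moreover, each $I_w$ is a direct summand of $\pi(\rbar)$.
\end{thmx}

The complex $C$ is arbitrary; it may be a compact induction or a supersingular representation. The proof uses only a short list of properties of $M_\infty$. In \S\ref{sec:arith} we call a module with these properties \emph{arithmetic}. It is a module over a versal ring $R$ of $\rhobar$, and it defines a functor $\fA$ by the same formula. The ring $R$ is graded by the characters of the torus $\mathrm{Aut}(\rhobar)$. A sheaf on $\cX_n$ pulls back to a graded $R$-module.

\begin{thmx}[Theorem \ref{thm:full}]\label{thm:B}
Let $M$ be an arithmetic module with non-zero ordinary part. Then $\fA(I_w)$ is a free module on the locus of upper triangular representations with diagonal $(\chi_{w(1)},\dots,\chi_{w(n)})$, and its rank $m$ is independent of $w$. If $M$ is graded and $m=1$, then $\fA$, viewed as a functor to graded modules, is fully faithful on the triangulated category generated by the $I_w$.
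\end{thmx}

\begin{rmkx}
We compare with earlier work. Hauseux \cite{Hau} computed the derived ordinary parts of the $I_w$. They show that the basic classes between distinct $I_w$ lie in degree $d$. When $d=1$ these are the extensions in the ordinary representation of Breuil--Herzig \cite{BH}, which are accessible through $\GL_2(\Qp)$; see also \cite{BC}. For $n=2$, $K$ unramified and $\rhobar$ sufficiently generic, Breuil--Herzig--Hu--Morra--Schraen \cite{BHHMS} split off the two principal series from $\pi(\rbar)$ in the minimal case, using explicit deformation rings. The fact that one ordering occurs only if all of them do is a companion forms statement, as in \cite{GG}.
\end{rmkx}

\begin{rmkx}
Our results fall well short of the whole conjecture. We do not construct the functor on $\cX_n$, and the target of our morphisms is always a principal series. Theorem \ref{thm:A} is unconditional, but the last assertion of Theorem \ref{thm:B} needs a grading, which we do not construct on $M_\infty$.
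\end{rmkx}

Applying Theorem \ref{thm:A} to $C=\cind_\rmK^G\sigma$ gives the following.

\begin{thmx}[Corollary \ref{cor:weights}]\label{thm:C}
Let $\sigma$ be any Serre weight such that $H^i(\ov B(\cO_K),\sigma^\vee\otimes\psi_w)\neq0$ for some $i$ and $w$. Then $\Hom_\rmK(\sigma,\pi(\rbar))\ne0$. In particular, $\rhobar$ has a potentially crystalline lift of every regular type whose reduction contains $\sigma$.
\end{thmx}

The case $i=0$ gives the ordinary weights. In contrast to the results obtained from local models \cite{LLHLM}, there is no depth condition on $\sigma$, and $K$ may be ramified. Necessary conditions for the existence of crystalline lifts are studied in \cite{BGK}.

We now outline the proof. Let $\nu=dn(n-1)/2$, let $N_0\subset\rmK$ be the upper unipotent subgroup, and let $v$ be an ordinary eigenvector for the ordering $w$. Its translate by the long Weyl element is a $\nu$-cocycle for $N_0$. This cocycle is a coboundary, but not $R$-linearly. The obstruction is an ordinary eigenvector $\Phi_w(v)$ for the opposite ordering $w^*$. In \S\ref{sec:LLC} we deduce all of the above from the next statement.

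\begin{thmx}[Theorem \ref{thm:unit}]\label{thm:D}
The composite $\Phi_{w^*}\Phi_w$ is multiplication by a $p$-adic unit.
\end{thmx}

We prove this in \S\ref{sec:dirac} by working at the Teichm\"uller lift of $\rhobar$, where the Sen operator $\Theta$ vanishes. By Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS}, the Casimir element acts on analytic vectors as the function $c=\Tr\tr\Theta^2$. Hence Kostant's Dirac operator and a matrix factorization of $-c$ add up to a differential. Its cohomology is a \emph{smooth} representation of $G$, on which $\Phi_w$ becomes the classical intertwining operator. This expresses $\Phi_{w^*}\Phi_w$ in terms of a Plancherel constant, the discriminant of $K$, and the Hessian of $c$. We compute the Hessian in \S\ref{sec:galois} by class field theory, and the three valuations cancel.

The Dirac operator is that of \cite{Kos}; see also \cite{HP,Mei}. The idea of treating it as a matrix factorization appears in Freed--Teleman \cite{FT}, and the Clifford action on Koszul factorizations is standard \cite{Dyc}. The special role of Hodge--Tate weight zero in completed cohomology was brought out by Pan \cite{Pan}.

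\section{Notations and preliminaries}

\subsection{Galois theory}
Let $q$ be the size of the residue field of $K$, let $\pi_K$ be a uniformizer, and let $\mathfrak d\in\Zp$ generate the discriminant of $K/\Qp$. We put $\Delta=\mathfrak d^{n(n-1)/2}$. Let $E/\Qp$ be a large finite extension with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We write $x\sim y$ if $x/y\in\cO^\times$. Note that $p$ is odd by \eqref{generic}.

We identify characters of $G_K$ and of $K^\times$, matching uniformizers with geometric Frobenius elements. Then $\veps=\Nm_{K/\Qp}\cdot|\ |$, and we give $\veps$ Hodge--Tate weight $1$. Let $\til\chi_i$ be the Teichm\"uller lift of $\chi_i$. Put $a_{ij}=1$ if $\chi_i\chi_j^{-1}$ is ramified and $a_{ij}=2$ otherwise, and let $a=\sum_{i<j}a_{ij}$.

\subsection{Reductive groups}
Let $B=TN$ and $\ov B=T\ov N$ be the upper and lower Borel subgroups of $G$. A subscript $0$ denotes intersection with $\rmK$. Let $w_0$ be the antidiagonal permutation matrix. For $w,w'\in S_n$ we put $w^*=ww_0$ and $\ell(w,w')=\ell(w^{-1}w')$.

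An element $t\in T$ with $tN_0t^{-1}\subset N_0$ acts on $N_0$-invariants by the Hecke operator $\sum_{x\in N_0/tN_0t^{-1}}xt$. Let $U$ be the operator attached to $\mathrm{diag}(\pi_K^{n-1},\dots,\pi_K,1)$. Inverting $U$ gives an action of $T$. If $X$ is locally admissible, then $U$ is locally finite on $X^{N_0}$, and $\Ord X$ is the summand on which it is invertible.

\subsection{Principal series}
For a complex $X$ of smooth $\F[G]$-modules, put $\cJ(X)=R\Gamma(N_0,X)[U^{-1}]$. We use the following known results.

\begin{prop}\label{prop:known}\leavevmode
\begin{enumerate}
\item \cite[Thm.~4.4.6]{EmOrd} Let $Y$ and $X$ be locally admissible torsion representations of $T$ and $G$. Evaluation on the $N_0$-fixed functions supported on $\ov BN_0$ gives $\Hom_G(\Ind_{\ov B}^GY,X)=\Hom_T(Y,\Ord X)$.
\item \cite{Hey} The derived functor $\Ind_B^G$ has a left adjoint, which is the twist of $\cJ[\nu]$ by a character.
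\item \cite[\S4.2]{Hau} We have $H^i\cJ(I_w)=\bigoplus_{d\ell(w,w')=i}\psi_{w'}$.
\item \cite[Thm.~3.1]{Her}, \cite{HV} Let $\sigma$ be a regular Serre weight with $\ov N$-coinvariants $\psi$, and write $\cH(\sigma)=\F[T_1,\dots,T_{n-1},T_n^{\pm1}]$. The localization of $\cind_\rmK^G\sigma$ at $T_1\cdots T_{n-1}$ is $\Ind_{\ov B}^G\cind_{T_0}^T\psi$.
\end{enumerate}
\end{prop}

The $\psi_w$ are pairwise distinct, and $I_w$ is also induced from a character of $B$. So (2) and (3) give
\begin{equation}\label{eq:adj}
\RHom_G(X,I_w)=\RHom_T(\cJ(X)[\nu],\psi_{w^*}),
\end{equation}
and in particular
\begin{equation}\label{eq:ext}
\Ext_G^i(I_w,I_{w'})=H^{i-d\ell(w,w')}(T,\F).
\end{equation}
Since $\zeta_p\notin K$, the ring $H^*(T,\F)$ is an exterior algebra on $n(d+1)$ generators.

\section{Deformations of a split representation}\label{sec:galois}

In \S\ref{subsec:coord} we choose coordinates on the deformation space of $\rhobar$. In \S\ref{subsec:hess} we compute the quadratic term of the Sen polynomial at the origin.

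\subsection{Coordinates}\label{subsec:coord}
Let $K'/K$ be the extension cut out by $\rhobar$. Its Galois group $\Gamma$ is abelian of order prime to $p$. All lifts of $\rhobar$ factor through an extension of $\Gamma$ by a pro-$p$ group, and we fix a splitting of it. Let $R$ represent the lifts which equal $\bigoplus\til\chi_i$ on $\Gamma$. The framed deformation ring of $\rhobar$ is a power series ring in $n^2-n$ variables over $R$. Conjugation by the diagonal torus grades $R$.

Put $V_{ij}=H^1(G_K,\cO(\til\chi_i\til\chi_j^{-1}))$. By \eqref{generic}, this module is free of rank $d$ if $i\neq j$ and of rank $d+1$ if $i=j$. We set
\[
V_0=\bigoplus_iV_{ii},\qquad V_w=\bigoplus_{i<j}V_{w(i)w(j)},\qquad V=V_0\oplus V_w\oplus V_{w^*}.
\]
Each $V_w$ has rank $\nu$, and we fix a generator $\omega_w$ of $\wedge^\nu V_w$.

As $H^2(G_K,\mathrm{ad}\,\rhobar)=0$, we have $R=\cO\DB{z}$. Here $z=(z_k)$ are homogeneous coordinates vanishing at $\bigoplus\til\chi_i$, dual to a basis $(\partial_k)$ of $V$ adapted to the $V_{ij}$. For $i\ne j$ we take the coordinates dual to $V_{ij}$ to be linear combinations of $(i,j)$ matrix entries. We write $t$ for the coordinates dual to $V_0$.

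Let $R_w$ be the quotient of $R$ by the coordinates dual to $V_{w^*}$. A stable flag is stable under $\Gamma$, so it is a coordinate flag. The locus where the coordinate flag with ordering $w$ is stable is formally smooth, has tangent space $V_0\oplus V_w$, and lies in $\Spec R_w$. Hence it equals $\Spec R_w$. The diagonal characters $\chi_i^{\mathrm{univ}}$ over $R_w$ have degree zero, so they take values in $\cO\DB{t}$. They identify $\cO\DB{t}$ with the universal deformation ring of $(\chi_1,\dots,\chi_n)$.

\subsection{The Sen operator at the origin}\label{subsec:hess}
Let $R^\rig$ be the ring of analytic functions on the generic fibre of $R$, an open polydisc. By \cite{Sen}, the characteristic polynomial of the Sen operator $\Theta$ has coefficients in $K\otimes_{\Qp}R^\rig$. Put
\[
c=\Tr_{K/\Qp}\tr(\Theta^2)\in R^\rig .
\]
Since $\Theta$ vanishes at the origin, we can write $c=\sum_{k,l}c_{kl}z_kz_l$ with $c_{kl}=c_{lk}\in R^\rig$. Let $b$ be the $E$-valued symmetric form on $V$ with matrix $(c_{kl}(0))$.

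\begin{prop}\label{prop:hess}
Each $V_w$ is isotropic for $b$, and $\det(b|_{V_w\times V_{w^*}})\sim\Delta^{-1}q^{-a}$.
\end{prop}

\begin{proof}
A class $u\in V$ restricts to a homomorphism $K'^\times\to M_n(\cO)$. The derivative $\Theta'(u)\in K'\otimes_{\Qp}M_n(E)$ of $\Theta$ is determined by the usual formula for the weights of a character:
\[
u(x)=\Tr_{K'/\Qp}\bigl(\Theta'(u)\log x\bigr),\qquad x\in\cO_{K'}^\times .
\]
We have $b(u,u')=[K':K]^{-1}\Tr_{K'/\Qp}\tr(\Theta'(u)\Theta'(u'))$. So $V_{ij}$ pairs only with $V_{ji}$, which proves the first claim.

Fix $i<j$ and put $\xi=\til\chi_i\til\chi_j^{-1}$. For a $\Zp[\Gamma]$-module $X$, let $X_\xi$ be the $\xi$-part of $X\otimes_{\Zp}\cO$. Let $\fm'$ be the maximal ideal of $\cO_{K'}$. Since $\xi\ne1$, the module $V_{ij}$ is the $\cO$-dual of $(1+\fm')_\xi$, and the latter is torsion free by \eqref{generic}. Thus $\det(b|_{V_{ij}\times V_{ji}})$ is, up to a unit, the inverse of the determinant of the trace pairing on
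\[
\log(1+\fm')_\xi\times\log(1+\fm')_{\xi^{-1}}.
\]
The groups $1+\fm'$ and $\fm'$ have the same graded pieces as $\Gamma$-modules, and $\log$ identifies $1+\fm'^k$ with $\fm'^k$ for large $k$. Hence $\log(1+\fm')_\xi$ and $\fm'_\xi$ have the same covolume, and likewise for $\xi^{-1}$.

Since $K'/K$ is tame, $\fm'_\xi$ and $\fm'_{\xi^{-1}}$ are free of rank one over $\cO_K\otimes_{\Zp}\cO$. Let $e'$ be the ramification index of $K'/K$. On each local factor of $\cO_K\otimes_{\Zp}\cO$, their generators are unit multiples of powers of a uniformizer of $K'$. The two exponents lie in $[1,e']$ and their sum is divisible by $e'$. Both equal $e'$ exactly when $\xi$ is unramified. So the product of the two modules is $\pi_K^{a_{ij}}\cO_K\otimes\cO$, and the trace pairing has determinant $\sim\mathfrak d\,q^{a_{ij}}$. Now take the product over $i<j$.
\end{proof}

\section{Arithmetic modules}\label{sec:arith}

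In \S\ref{subsec:axioms} we list the properties of $M_\infty$ that we use, and in \S\ref{subsec:an} we draw consequences for analytic vectors. The maps $\Phi_w$ are defined in \S\ref{subsec:Phi}.

\subsection{Definition and existence}\label{subsec:axioms}
Put $h=n+\nu$. For a dominant weight $\lambda$ of $\mathrm{Res}_{K/\Qp}\GL_n$, let $W(\lambda)$ be a $\rmK$-stable lattice in the corresponding algebraic representation.

\begin{defn}\label{defn:arith}
An \emph{arithmetic module} is a compact $R$-module $M$ with a commuting continuous action of $G$ satisfying the following.
\begin{enumerate}
\item For some $s_1,\dots,s_h\in\fm_R$, the module $M$ is finite projective over $\cO\DB{s}\DB{\rmK}$.
\item The ring $R$ acts on $M\otimes_{\cO\DB{\rmK}}W(\lambda)$ through its crystalline quotient with labelled Hodge--Tate weights $(\lambda_i+1-i)_i$.
\item The Pontryagin dual $M^\ord$ of $\Ord(M^\vee)$ is a direct sum of $R_w$-modules $M_w$, and $T$ acts on $M_w^\vee$ by $\bigotimes_i\chi_{w(i)}^{\mathrm{univ}}\veps^{i-1}$.
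\end{enumerate}
\end{defn}

\begin{lem}\label{lem:free}
Each $M_w$ is free over $R_w$ of some finite rank $m_w$.
\end{lem}

\begin{proof}
The module $M^\ord$ is a summand of $M_{N_0}$, so it is projective over $\cO\DB{s}\DB{T_0}$. It is finitely generated because $\Ord$ preserves admissibility \cite{EmOrd}. So a non-zero $M_w$ has depth $1+h+nd=\dim R_w$, and $R_w$ is regular.
\end{proof}

\begin{prop}\label{prop:exist}
Let $p\nmid2n$ and let $M_\infty$ be the patched module of \cite{CEGGPS} at $\rhobar$. There is a sequence $y$ in $\fm_{R_\infty}$, regular on $M_\infty/\varpi$, such that $M_\infty/(y)$ is arithmetic.
\end{prop}

\begin{proof}
Write $R_\infty=R\widehat\otimes_\cO A$, where $A$ is $\cO$-flat. We use the following facts from \cite[Prop.~2.10, Lem.~4.17, 4.18]{CEGGPS}. The module $M_\infty$ is finite projective over $S_\infty\DB{\rmK}$ for a power series ring $S_\infty$. For a lattice $\sigma^\circ$ in a locally algebraic type, $M_\infty(\sigma^\circ)$ is maximal Cohen--Macaulay over $R(\sigma)\widehat\otimes A$. Here $R(\sigma)$ is the potentially crystalline quotient of $R$, which has dimension $1+h$. Finally, the Hecke algebra acts on $M_\infty(\sigma^\circ)[1/p]$ through the local Langlands correspondence.

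Let $Q$ be the module of coinvariants of $M_\infty/\varpi$ under a pro-$p$ Sylow subgroup of $\rmK$. It is free over $S_\infty/\varpi$, and it is a successive extension of the patched modules of Serre weights. So it is Cohen--Macaulay of dimension $h+\dim A/\varpi$, and it is supported on $\Spec\ov R\widehat\otimes A$ for a quotient $\ov R$ of $R/\varpi$ of dimension $h$. Choose $s\subset R$ and $y\subset A$ lifting systems of parameters of $\ov R$ and $A/\varpi$. Then $Q$ is finite free over $\F\DB{s,y}$. As $M_\infty$ is projective over $\cO\DB{\rmK}$, Nakayama's lemma shows that it is finite projective over $\cO\DB{s,y}\DB{\rmK}$. This gives (1), and (2) is among the facts just recalled.

It suffices to check (3) for $M_\infty$. The module $M_\infty^\ord$ is projective over $S_\infty\DB{T_0}$. So it embeds in the product of its specializations at the finite order characters of $T_0$ with pairwise distinct components. After inverting $p$, each specialization is the ordinary summand of $M_\infty(\sigma^\circ)[1/p]$ for a principal series type. The ring $R(\sigma)\widehat\otimes A$ is reduced, so we may check (3) at the closed points of the support. At such a point, weak admissibility gives a stable flag with the stated graded pieces, as in \cite[\S2.7]{Ger}. We conclude by \S\ref{subsec:coord}.
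\end{proof}

\begin{rmk}\label{rmk:nonzero}
The globalization of $\rhobar$ can be chosen so that $M_\infty^\ord\ne0$. Indeed, $\rhobar$ has an ordinary crystalline lift which is a sum of characters. This lift is potentially diagonalizable, so it can be placed on an automorphic component; see \cite[\S2.1, \S5]{CEGGPS}.
\end{rmk}

\subsection{Analytic vectors}\label{subsec:an}
Fix an arithmetic module $M$. Put $\Pi^\circ=\Hom^{\mathrm{cts}}_\cO(M,\cO)$ and $\Pi=\Pi^\circ[1/p]$, and define $A_w^\circ$ and $A_w$ from $M_w$ in the same way. On $\Pi^{N_0}$, the operators $U^{k!}$ converge pointwise to a projector onto $\bigoplus_wA_w$. On the kernel of this projector, $U^k$ tends pointwise to zero.

The elements $1+z_k$ generate a group $Z\simeq\Zp^{\mathrm{rk}\,V}$ acting on $\Pi$. Let $\Pi^\an$ be the space of locally analytic vectors for $Z\times G$. It is a module over $R^\rig$. By \cite[\S3.1]{BHS}, it can also be defined using the $s_i$ in place of the $z_k$. So, as a representation of $\rmK$, it is a summand of a finite sum of copies of $C^{\mathrm{la}}(\Zp^h\times\rmK,E)$.

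Let $\fg=\ov\fn\oplus\ft\oplus\fn$ be the Lie algebra of $G$ over $\Qp$, tensored with $E$. We give it the form $(X,Y)=\Tr_{K/\Qp}\tr(XY)$. Let $\Omega$ be the Casimir element and $\varrho$ the half sum of the positive roots. We let $\fg$ act on $\Pi^\an$ by the shifted action
\[
X*v=Xv-\tfrac{n-1}{2}\Tr_{K/\Qp}\tr(X)\,v .
\]

\begin{lem}\label{lem:an}\leavevmode
\begin{enumerate}
\item We have $H^i(\fn,\Pi^\an)=0$ for $i>0$.
\item The element $\Omega+(\varrho,\varrho)$ acts on $\Pi^\an$ as $c$.
\item We have $(\Pi^\an)^{N_0}=\bigoplus_wA_w^\an\oplus A_{\mathrm{nil}}$, where $A_w^\an$ is the space of $Z$-analytic vectors in $A_w$. For every $\alpha\in\cO^\times$, the operator $U-\alpha$ is bijective on $A_{\mathrm{nil}}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the Poincar\'e lemma for locally analytic functions.

Part (2) is due to \cite{DPS}, and we recall the argument. Polynomial functions are dense in $C^{\mathrm{la}}(\rmK,E)$, so the $W(\lambda)$-isotypic subspaces span a dense subspace of $\Pi^\an$. On each of them, both operators act by the sum of the $(\lambda_i+1-i)^2$ over all $i$ and all embeddings, by Definition \ref{defn:arith}(2).

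For (3), let $v\in(\Pi^\an)^{N_0}$. It is rigid analytic for $Z'\times\rmK'$, where $Z'\subset Z$ is open and $\rmK'$ is a small principal congruence subgroup. Let $t$ be the element defining $U$. For $x\in N_0$ and $g\in\rmK'$ we can write $(xt)^{-1}g(xt)=\ov bx'$, where $x'\in N_0$ and $\ov b\in\ov B\cap\rmK'$ are integral analytic functions of $g$. Then $gxtv=xt\ov bv$. So $U$ does not increase the analytic norm on $N_0$-fixed vectors; compare \cite[\S4.2]{EmJac}.

Consequently the Mahler coefficients of the orbit maps of the $U^kv$ decay exponentially, uniformly in $k$. A subsequence of $(U^kv)$ which converges in $\Pi$ therefore converges in a Banach space of analytic vectors. Hence the projector preserves $(\Pi^\an)^{N_0}$. On its kernel $A_{\mathrm{nil}}$, the series $\sum_k\alpha^{-k-1}U^k$ converges pointwise.

It remains to see that a $Z$-analytic $v\in A_w$ lies in $\Pi^\an$. It is $T$-analytic, because $T$ acts through $R$. By Proposition \ref{prop:known}(1) and a passage to the limit, there is a continuous equivariant map $\Ind_{\ov B}^GA_w\to\Pi$. It sends to $v$ the function which is supported on $\ov BN_0$ and equal to $v$ on $N_0$. That function is a locally analytic vector.
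\end{proof}

\subsection{The integral intertwining map}\label{subsec:Phi}
For an $R$-module $X$, let $\Kos(X)=X\otimes_\cO\wedge^\bullet V$ with differential $\sum_kz_k\,\partial_k\wedge$. Let $L_w\subset A_w^\circ$ be the common kernel of the $z_k$. By Lemma \ref{lem:free}, $L_w$ is free of rank $m_w$ over $\cO$, and the inclusion
\begin{equation}\label{eq:kos}
L_w\otimes\wedge^\bullet V_{w^*}\hookrightarrow\Kos(A_w^\circ)
\end{equation}
is a $T$-equivariant quasi-isomorphism, with zero differential on the left. The same holds modulo $\varpi$. It also holds for $A_w^\an$, after inverting $p$ on the left.

The group $N_0$ is an iterated extension of $\nu$ copies of $\Zp$. We compute its cohomology by a complex $C^\bullet(N_0,X)$ coming from a minimal free resolution of $\Zp$ over $\Zp\DB{N_0}$. This complex has length $\nu$, with $C^\nu(N_0,X)=X$ and $H^\nu(N_0,X)=X_{N_0}$. By projectivity of $M$, the complex $C^\bullet(N_0,\Pi^\circ)$ resolves $(\Pi^\circ)^{N_0}$.

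\begin{defn}\label{defn:Phi}
For $v\in L_w$, the element $w_0v\in C^\nu(N_0,\Pi^\circ)\otimes\wedge^0V$ is a cocycle in
\[
\Kos(C^\bullet(N_0,\Pi^\circ))\simeq\Kos((\Pi^\circ)^{N_0}).
\]
We define $\Phi_w(v)\in L_{w^*}$ by requiring that its projection to $H^\nu\Kos(A_{w^*}^\circ)$ be $\Phi_w(v)\otimes\omega_w$.
\end{defn}

This construction commutes with reduction modulo $\varpi$. It also has a Lie algebra version. The group $N$ acts smoothly on $(\Pi^\an)^\fn$. Let
\[
\mathrm{pr}_w:(\Pi^\an)^\fn\to A_w^\an
\]
be the average over $N_0$ followed by the projection of Lemma \ref{lem:an}(3). Let $\mathrm{vol}\in\wedge^\nu\fn^*$ take the value $1$ on a $\Zp$-basis of the strictly upper triangular matrices over $\cO_K$.

\begin{lem}\label{lem:lie}
There is $c_0\in\cO^\times$ with the following property. For $v\in L_w$, the map $\mathrm{pr}_{w^*}$ sends the class of $w_0v\otimes\mathrm{vol}$ in
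\[
H^\nu\Kos(C^\bullet(\fn,\Pi^\an))=H^\nu\Kos((\Pi^\an)^\fn)
\]
to $c_0\Phi_w(v)\otimes\omega_w$.
\end{lem}

\begin{proof}
Our resolution stays exact after base change to the distribution algebra $D(N_0)$, by \cite[Thm.~5.2]{ST}. So it receives a map from the Chevalley--Eilenberg complex $D(N_0)\otimes\wedge^\bullet\fn$. This gives a natural map $C^\bullet(N_0,X)\to C^\bullet(\fn,X)$ for $D(N_0)$-modules $X$, which is the inclusion on $H^0$. In degree $\nu$ it has the form $x\mapsto\kappa x\otimes\mathrm{vol}$ for some $\kappa\in D(N_0)$.

For $X=E$ this map is Lazard's isomorphism. It takes a generator of $H^\nu(N_0,\Zp)$ to a unit multiple of $\mathrm{vol}$: this is clear for $\Zp$, and follows for $N_0$ from the Hochschild--Serre spectral sequence. So the augmentation $\kappa_0$ of $\kappa$ is a unit.

Finally, $\kappa-\kappa_0$ is a finite sum of elements $(x-1)\kappa_x$ with $x\in N_0$ and $\kappa_x\in D(N_0)$. Each $\kappa_xw_0v\otimes\mathrm{vol}$ is again a cocycle, so these terms disappear on averaging. We take $c_0=\kappa_0^{-1}$.
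\end{proof}

\section{Dirac cohomology}\label{sec:dirac}

In \S\ref{subsec:complex} we attach a smooth representation $\cD$ of $G$ to $M$. In \S\ref{subsec:jac} we find the relevant part of its Jacquet module. We prove Theorem \ref{thm:D} in \S\ref{subsec:unit}. Tensor products of $\mathbf Z/2$-graded spaces follow the Koszul sign rule.

\subsection{The Dirac complex}\label{subsec:complex}
Let $\Cl(\fg)$ be the Clifford algebra with relations $XY+YX=2(X,Y)$. Put
\[
S=\Cl(\fg)/\Cl(\fg)\fn=\wedge^\bullet\ov\fn\otimes S_0,\qquad S_0=\Cl(\ft).
\]
Under the spin map $\mathrm{sp}:\fg\to\Cl(\fg)$, the space $S$ is a sum of irreducible modules of highest weight $\varrho$, with highest weight space $S_0$. So $\mathrm{sp}-\frac{n-1}2\Tr\tr$ integrates to an algebraic action of $G$ on $S$, compatible with Clifford multiplication. The group $B$ acts on $S_0$ by $\bigotimes_i\Nm^{1-i}$.

We identify $\ov\fn$ with $\fn^*$ using the form. Kostant's cubic Dirac operator $D_\fg\in U(\fg)\otimes\Cl(\fg)$ is odd and $G$-invariant. It has the following properties; see \cite{Kos}, \cite[Ch.~9]{HP} and \cite[Ch.~7, 8]{Mei}.
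\begin{enumerate}
\item[(D1)] $D_\fg^2=\Omega+(\varrho,\varrho)$.
\item[(D2)] $[D_\fg,1\otimes X]=2(X\otimes1+1\otimes\mathrm{sp}(X))$ for $X\in\fg$.
\item[(D3)] Let $Y$ be a $\fg$-module. On $Y\otimes S=C^\bullet(\fn,Y)\otimes S_0$, the operator $D_\fg$ has components of degrees $1$, $0$ and $-1$, and the first is the Chevalley--Eilenberg differential. On $Y^\fn\otimes S_0$ it acts as $\sum_j(H_j+\varrho(H_j))\otimes H^j$, for dual bases $(H_j)$ and $(H^j)$ of $\ft$.
\end{enumerate}

Let $\iota_k$ be the contraction on $\wedge^\bullet V$ dual to $\partial_k$. On $\Pi^\an\otimes S\otimes\wedge^\bullet V$ we define
\[
D_R=\sum_kz_k\,\partial_k\wedge-\sum_{k,l}c_{kl}z_l\,\iota_k,\qquad
\gamma(\partial_l)=\partial_l\wedge+\sum_kc_{kl}\,\iota_k,\qquad D=D_\fg+D_R .
\]
Then $D_R^2=-c$. So $D^2=0$ by (D1) and Lemma \ref{lem:an}(2).

\begin{defn}
We let $\cD$ be the cohomology of $(\Pi^\an\otimes S\otimes\wedge^\bullet V,D)$.
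\end{defn}

The operators $\gamma(u)$ for $u\in V$ anticommute with $D$ and commute with $G$. Each $z_k=[D,\iota_k]$ acts on $\cD$ by zero. Therefore $[\gamma(u),\gamma(u')]=2b(u,u')$ on $\cD$.

\begin{lem}
The action of $G$ on $\cD$ is smooth.
\end{lem}

\begin{proof}
The two shifts by $\frac{n-1}2\Tr\tr$ are chosen so that $X\otimes1+1\otimes\mathrm{sp}(X)$, formed with the action $*$, is the derivative of the diagonal action of $G$. By (D2), it takes cocycles to coboundaries. Let $\xi$ be a cocycle. For small $X$, the series $\xi'=\sum_kX^k\xi/(k+1)!$ converges to a cocycle, and $(\exp X-1)\xi=X\xi'$.
\end{proof}

We define the \emph{degree} on this complex to be the sum of the degrees in $\wedge^\bullet\ov\fn$ and $\wedge^\bullet V$. Then $D=D_1+D_0+D_{-1}$, where $D_1$ is the differential of $\Kos(C^\bullet(\fn,\Pi^\an))\otimes S_0$.

\begin{lem}\label{lem:filt}
Let $X$ be a vector space graded in finitely many degrees, with a differential $D=D_1+D_0+D_{-1}$. Let $X'$ be a graded subcomplex whose inclusion is a quasi-isomorphism for $D_1$.
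\begin{enumerate}
\item The inclusion is a quasi-isomorphism for $D$.
\item Suppose that the top component of a $D$-cocycle $\xi$ is $D_1$-cohomologous to $\xi'\in X'$. Then $\xi$ is $D$-cohomologous to the sum of $\xi'$ and terms of lower degree in $X'$.
\end{enumerate}
\end{lem}

\begin{proof}
The top component of a $D$-cocycle in $X/X'$ is a $D_1$-cocycle, so it equals $D_1\zeta$ for some $\zeta$. Subtracting $D\zeta$ lowers the top degree. Iterating proves (1). For (2), first subtract $D\zeta$, where $D_1\zeta$ is the difference between the top component and $\xi'$. Then iterate as before.
\end{proof}

\subsection{The Jacquet module}\label{subsec:jac}
By Lemmas \ref{lem:an}(1) and \ref{lem:filt}, $\cD$ is the cohomology of the $B$-stable subcomplex $(\Pi^\an)^\fn\otimes S_0\otimes\wedge^\bullet V$. Let $\cD_w$ be the cohomology of the subcomplex $A_w^\an\otimes S_0\otimes\wedge^\bullet V$. The map $\mathrm{pr}_w$ induces a surjection
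\[
\lambda_w:\cD\to\cD_w
\]
commuting with $\gamma$.

By Definition \ref{defn:arith}(3), the operators $H+\varrho(H)$ in (D3) act on $A_w^\an$ through the Hodge--Tate--Sen weights of the $\chi_i^{\mathrm{univ}}$. These are functions of $t$ vanishing at the origin. So $D$ is zero on $L_w\otimes S_0\otimes\wedge^\bullet V$, and \eqref{eq:kos} and Lemma \ref{lem:filt} give
\begin{equation}\label{eq:Dw}
\cD_w=L_w\otimes S_0\otimes\wedge^\bullet V_{w^*}.
\end{equation}
We write $[v\otimes s]$ for the class of $v\otimes s\otimes1$, in $\cD_w$ or in $\cD$.

\begin{lem}\label{lem:cliff}
On \eqref{eq:Dw}, the operator $\gamma(u)$ for $u\in V_{w^*}$ is exterior multiplication by $u$. For $u\in V_w$ we have $\gamma(u)[v\otimes s]=0$. Consequently
\[
\gamma(\omega_w)\gamma(\omega_{w^*})[v\otimes s]=\pm2^\nu\det(b|_{V_w\times V_{w^*}})\,[v\otimes s].
\]
\end{lem}

\begin{proof}
The first claim holds because $V_{w^*}$ is isotropic. Let $\partial_k\in V_w$. By Lemma \ref{lem:free}, there is $v'\in A_w^\an$ with $z_kv'=v$ which is killed by the other coordinates. Then $D(v'\otimes s\otimes1)=\gamma(\partial_k)(v\otimes s\otimes1)$. The last formula follows from the Clifford relations.
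\end{proof}

Let $\delta_B$ be the modulus character. Put
\[
\vartheta_w=\textstyle\bigotimes_i\til\chi_{w(i)}|\ |^{n-i}=\delta_B^{1/2}\,|\det|^{(n-1)/2}\bigotimes_i\til\chi_{w(i)},\qquad\tau_w=\Ind_B^G\vartheta_w .
\]

\begin{lem}\label{lem:jac}
The map $\lambda_w$ is the largest quotient of $\cD$ on which $B$ acts by $\vartheta_w$.
\end{lem}

\begin{proof}
Let $X$ be a representation of $B$ over $E$ which is smooth for $N$. Averaging identifies $X_N$ with $X^{N_0}[U^{-1}]\otimes\delta_B$. By Lemma \ref{lem:an}(3), $\cD^{N_0}$ is the sum of the $\cD_{w'}$ and the contribution of $A_{\mathrm{nil}}$. By \eqref{eq:Dw}, the torus acts on $\cD_{w'}\otimes\delta_B$ by
\[
\delta_B\cdot\textstyle\bigotimes_i\til\chi_{w'(i)}\veps^{i-1}\Nm^{1-i}=\vartheta_{w'} .
\]
These characters are distinct. The character $\vartheta_w$ corresponds to a unit eigenvalue $\alpha$ of $U$ on $(\Pi^\an)^{N_0}$. As $U-\alpha$ is bijective on $A_{\mathrm{nil}}$, that summand contributes nothing.
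\end{proof}

Each $\tau_w$ is a twist of a regular unitary principal series. So it is absolutely irreducible, and its Jacquet module is multiplicity free. Let $\cM_w:\tau_w\to\tau_{w^*}$ be the standard intertwining operator, the analytic continuation of $\int_Nf(w_0xg)\,dx$ where $N_0$ has volume $1$. Let $\mu$ be the scalar $\cM_{w^*}\cM_w$. It also equals $\cM_w\cM_{w^*}$.

Up to sign, $\mu$ is a product of rank one factors indexed by $i<j$; see \cite[\S4.5]{Bump} for their values. The factor is $q^{-1}$ if $\chi_i\chi_j^{-1}$ is ramified. Otherwise it is
\[
\frac{(1-q^{-1}x)(1-q^{-1}x^{-1})}{(1-x)(1-x^{-1})},\qquad x=\til\chi_i\til\chi_j^{-1}(\pi_K),
\]
and $1-x$ is a unit. Hence
\begin{equation}\label{eq:mu}
\mu\sim q^{-a}.
\end{equation}

Let $\pi_w:\cD\to\tau_w\otimes\cD_w$ be the $G$-equivariant map $\xi\mapsto(g\mapsto\lambda_w(g\xi))$.

\begin{lem}\label{lem:beta}
There are isomorphisms $\beta_w:\cD_w\to\cD_{w^*}$ commuting with $\gamma$ such that
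\[
\pi_{w^*}=(\cM_w\otimes\beta_w)\pi_w,\qquad\mu\,\beta_{w^*}\beta_w=1 .
\]
\end{lem}

\begin{proof}
The image of $(\pi_w,\cM_w^{-1}\pi_{w^*})$ has the form $\tau_w\otimes L$ for a $\gamma$-stable subspace $L\subset\cD_w\oplus\cD_{w^*}$. Evaluation at $1$ makes $L$ a quotient of $\cD$ on which $B$ acts by $\vartheta_w$. By Lemma \ref{lem:jac}, the projection $L\to\cD_w$ is bijective. The same holds for $\cD_{w^*}$ by symmetry. Let $\beta_w$ be the map with graph $L$. The last relation follows by applying the first one twice.
\end{proof}

\subsection{The composite of the intertwining maps}\label{subsec:unit}

\begin{thm}\label{thm:unit}
The endomorphism $\Phi_{w^*}\Phi_w$ of $L_w$ is multiplication by an element of $\cO^\times$. In particular, each $\Phi_w$ is an isomorphism.
\end{thm}

\begin{proof}
We first describe the action of $w_0$ on $S_0$. Let $e\in\Cl(\fg)$ be the product of the basis vectors of $\fn$ used to define $\mathrm{vol}$, and let $\ov e$ be its conjugate by $w_0$. The space $S_0$ is the subspace of $S$ killed by Clifford multiplication by $\fn$. So $w_0S_0=\ov eS_0$, and we define $J:S_0\to S_0$ by $w_0s=\ov eJs$. The pairing between the two bases has determinant $\sim\Delta$, and
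\[
s=w_0\ov eJs=e\ov eJ^2s .
\]
Therefore $J^2$ is a scalar with $J^2\sim\Delta^{-1}$. Also $\ov e$, viewed in $\wedge^\nu\fn^*$, is a unit multiple of $\Delta\cdot\mathrm{vol}$.

Fix $v\in L_w$ and a non-zero $s\in S_0$ of pure parity. Let $\xi=[v\otimes s]\in\cD$. We compute $\lambda_{w^*}(w_0\xi)$ in two ways.

Let $\phi\in\tau_{w^*}$ be supported on $Bw_0N_0$ and equal to $1$ on $w_0N_0$. Both $\xi$ and $\phi$ are $N_0$-fixed Hecke eigenvectors whose images in the Jacquet module have character $\vartheta_w$. Such eigenvectors in $\tau_w$ form a line, and $(\cM_{w^*}\phi)(1)=1$. So $\pi_w(\xi)=\cM_{w^*}\phi\otimes[v\otimes s]$. By Lemma \ref{lem:beta}, we get $\pi_{w^*}(\xi)=\mu\phi\otimes\beta_w[v\otimes s]$. Evaluating at $w_0$ gives
\[
\lambda_{w^*}(w_0\xi)=\mu\,\beta_w[v\otimes s].
\]
By Lemma \ref{lem:cliff}, this element is killed by $\gamma(V_w)$. It therefore lies in the top degree part $L_{w^*}\otimes S_0\otimes\omega_w$ of $\cD_{w^*}$.

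On the other hand, $w_0\xi$ is represented by $w_0v\otimes\ov eJs\otimes1$, which has degree $\nu$. We apply Lemma \ref{lem:filt}(2) to the two subcomplexes used in \S\ref{subsec:jac}. By Lemma \ref{lem:lie}, the degree $\nu$ component of $\lambda_{w^*}(w_0\xi)$ is a unit multiple of $\Delta\,\Phi_w(v)\otimes Js\otimes\omega_w$. Thus
\begin{equation}\label{eq:key}
\mu\,\beta_w[v\otimes s]=c_1\Delta\,\gamma(\omega_w)[\Phi_w(v)\otimes Js],
\end{equation}
where $c_1\in\cO^\times$ is independent of $v$.

Now apply $\mu\beta_{w^*}$ to \eqref{eq:key}. The left side becomes $\mu[v\otimes s]$. On the right we move $\beta_{w^*}$ past $\gamma(\omega_w)$, and then use \eqref{eq:key} for $w^*$ and Lemma \ref{lem:cliff}. We obtain
\[
\mu\,[v\otimes s]=c_2\,\Delta^2\det(b|_{V_w\times V_{w^*}})\,[\Phi_{w^*}\Phi_w(v)\otimes J^2s],
\]
with $c_2\in\cO^\times$ independent of $v$. So $\Phi_{w^*}\Phi_w$ is a scalar. By \eqref{eq:mu} and Proposition \ref{prop:hess}, this scalar is
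\[
\sim\frac{\mu}{\Delta\det(b|_{V_w\times V_{w^*}})}\sim\frac{q^{-a}}{\Delta\cdot\Delta^{-1}q^{-a}}=1.\qedhere
\]
\end{proof}

\section{Applications to the $p$-adic local Langlands program}\label{sec:LLC}

We now reduce modulo $\varpi$, indicating this by a bar. Thus $\ov\Pi=\Pi^\circ/\varpi=(M/\varpi)^\vee$, and
\[
\fA(C)=\RHom_G(C,\ov\Pi)^\vee
\]
is a complex of compact $\ov R$-modules. Let $Y=\Kos(\ov\Pi)$ be the derived $\fm_R$-eigenspace. By construction,
\begin{equation}\label{eq:Y}
\RHom_G(C,Y)=\RHom_{\ov R}(\fA(C),\F).
\end{equation}

\subsection{Faithfulness}
Proposition \ref{prop:known}(1) gives a map $f_w:I_w\otimes\ov L_w\to\ov\Pi[\fm_R]\to Y$.

\begin{thm}\label{thm:split}
The map $f_w$ has a retraction in the derived category of smooth $\F[G]$-modules. If $m_w>0$, then $\fA$ is injective on $\Ext^i_G(C,I_w)$ for all $C$ and $i$.
\end{thm}

\begin{proof}
The terms of $Y$ are $N_0$-acyclic, so $\cJ(Y)=\Kos(\Ord\ov\Pi)$. By \eqref{eq:kos}, this complex of $T$-modules is the direct sum of its shifted cohomology groups. Consider its projection onto the summand $\ov L_{w^*}\otimes\omega_w$ in degree $\nu$, on which $T$ acts by $\psi_{w^*}$. By \eqref{eq:adj}, it defines a morphism
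\[
r:Y\to I_w\otimes\ov L_{w^*}.
\]
By \eqref{eq:ext}, we have $rf_w=1\otimes\varphi$ for a linear map $\varphi:\ov L_w\to\ov L_{w^*}$.

Let $F\in I_w$ be supported on $\ov BN_0$ and equal to $1$ on $N_0$, so that $f_w(F\otimes v)=v$. By Definition \ref{defn:Phi}, the map
\[
H^\nu\cJ(I_w)\otimes\ov L_w\to H^\nu\cJ(Y)\to\ov L_{w^*}
\]
sends the class of $w_0F\otimes v$ to $\ov\Phi_w(v)$. This map corresponds to $rf_w$ under \eqref{eq:adj}, and $H^\nu\cJ(I_w)$ is a line. So $\varphi$ is invertible by Theorem \ref{thm:unit}, and $f_w$ has a retraction.

Now let $\alpha:C\to I_w[i]$ satisfy $\fA(\alpha)=0$. Choose a non-zero $v\in\ov L_w$, and let $f_v:I_w\to Y$ be the resulting split monomorphism. Then $f_v\alpha=0$ by \eqref{eq:Y}, and so $\alpha=0$.
\end{proof}

\subsection{Full faithfulness}
Put $B_w=\ov R_w/(t)$. This is the ring of the locus of upper triangular representations with diagonal $(\chi_{w(1)},\dots,\chi_{w(n)})$. We call $M$ \emph{graded} if it is the product of $G$-stable weight spaces, compatibly with the grading of $R$.

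\begin{thm}\label{thm:full}
Let $M$ be an arithmetic module with $M^\ord\ne0$.
\begin{enumerate}
\item The complex $\fA(I_w)$ is a free $B_w$-module of rank $m_w$, placed in degree zero.
\item All the $m_w$ are equal to the same integer $m>0$.
\item If $M$ is graded and $m=1$, then $\fA$ identifies $\Ext^*_G(I_w,I_{w'})$ with the part of weight zero in $\Ext^*_{\ov R}(\fA(I_w),\fA(I_{w'}))$, for all $w$ and $w'$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Choose a regular Serre weight $\sigma$ with $\ov N$-coinvariants $\psi_w|_{T_0}$. By Proposition \ref{prop:known}(4), $I_w$ is resolved by the Koszul complex of $\cind_\rmK^G\sigma$ on operators $T_i-\alpha_i$, with $\alpha_i\in\F^\times$. So $\RHom_G(I_w,\ov\Pi)$ is the Koszul complex of these operators on $\Hom_\rmK(\sigma,\ov\Pi)$.

The algebra $\cH(\sigma)$ acts locally finitely on this space, and only the summand on which all $T_i$ are invertible contributes. By parts (1) and (4) of Proposition \ref{prop:known}, that summand is $\Hom_{T_0}(\psi_w,\Ord\ov\Pi)$. Since $M_w$ is flat over $\cO\DB{t}$, we get $\fA(I_w)=\ov M_w/(t)$. Now use Lemma \ref{lem:free}.

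(2) Put $k=d\ell(w,w')$, and let $B_{w,w'}=B_w\otimes_{\ov R}B_{w'}$. Resolve $\fA(I_w)$ by the Koszul complex on the coordinates dual to $V_0\oplus V_{w^*}$. The $k$ coordinates dual to $V_{w^*}\cap V_{w'}$ form a regular sequence on $\fA(I_{w'})$, and the others act by zero. Hence
\begin{equation}\label{eq:galext}
\Ext^{k+i}_{\ov R}(\fA(I_w),\fA(I_{w'}))=\Hom_{B_{w,w'}}\bigl(B_{w,w'}^{m_w},B_{w,w'}^{m_{w'}}\bigr)\otimes\wedge^k(V_{w^*}\cap V_{w'})\otimes\wedge^i\bigl(V_0\oplus(V_{w^*}\cap V_{w'^*})\bigr).
\end{equation}

Let $\eta$ generate the line $\Ext^k_G(I_w,I_{w'})$. By \eqref{eq:galext}, $\fA(\eta)$ is given by a matrix $X$ over $B_{w,w'}$. For every non-zero $v\in\ov L_{w'}$, Theorem \ref{thm:split} gives $f_v\eta\neq0$. By \eqref{eq:Y}, this says that no non-zero functional $\fA(I_{w'})\to\F$ kills $\fA(\eta)$. So $X$ is surjective modulo the maximal ideal, and $m_w\ge m_{w'}$. By symmetry the ranks are equal, and $X$ is invertible.

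(3) In this case $\fA(\eta)$ has weight zero and generates the $B_{w,w'}$-module \eqref{eq:galext} for $i=0$. The coordinates of $B_{w,w'}$ are dual to $V_w\cap V_{w'}$. So their weights, like the weights of the vectors in $V_{w^*}$, are negative roots for the ordering $w$. It follows that the weight zero part of \eqref{eq:galext} is $\F\,\fA(\eta)\otimes\wedge^iV_0$. Since $V_0$ has rank $n(d+1)$, this space has the same dimension as $\Ext^{k+i}_G(I_w,I_{w'})$, by \eqref{eq:ext}. The map between the two is injective by Theorem \ref{thm:split}.
\end{proof}

\subsection{The patched module and Serre weights}
For the rest of the paper, let $p\nmid2n$ and assume that $M_\infty^\ord\neq0$; see Remark \ref{rmk:nonzero}. Let $M=M_\infty/(y)$ be as in Proposition \ref{prop:exist}. Then $M^\ord\ne0$ by Nakayama's lemma, so all $m_w$ are positive.

\begin{cor}\label{cor:patched}
The functor $\fA_\infty$ is injective on $\Ext^*_G(C,I_w)$ for all $C$ and $w$, and $I_w$ is a direct summand of $\pi(\rbar)$.
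\end{cor}

\begin{proof}
Since $y$ is regular on $M_\infty/\varpi$, the functor $\fA$ is the composite of $\fA_\infty$ with the Koszul complex on $y$. So the first claim follows from Theorem \ref{thm:split}.

The local ring $R_\infty$ acts on the finite non-zero module $\ov L_w$. Hence some non-zero $v\in\ov L_w$ is killed by $\fm_{R_\infty}$. For this $v$, the split monomorphism $f_v:I_w\to Y$ factors through $\pi(\rbar)$.
\end{proof}

\begin{cor}\label{cor:weights}
Let $\sigma$ be a Serre weight with $H^*(\ov B_0,\sigma^\vee\otimes\psi_w)\ne0$ for some $w$. Then $\Hom_\rmK(\sigma,\pi(\rbar))\neq0$, and $\rhobar$ has a potentially crystalline lift of every regular type whose reduction contains $\sigma$.
\end{cor}

\begin{proof}
By the Iwasawa decomposition and Shapiro's lemma, the hypothesis says that
\[
\Ext^*_G(\cind_\rmK^G\sigma,I_w)\ne0 .
\]
So $\fA_\infty(\cind_\rmK^G\sigma)=M_\infty(\sigma)$ is non-zero by Corollary \ref{cor:patched}. The space $\Hom_\rmK(\sigma,\pi(\rbar))$ is dual to $M_\infty(\sigma)/\fm_{R_\infty}$, so it is non-zero as well.

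If $\sigma$ occurs in the reduction of a lattice $\sigma^\circ$ in a locally algebraic type, then $M_\infty(\sigma^\circ)\ne0$ by exactness. Hence the corresponding potentially crystalline deformation ring is non-zero.
\end{proof}

\begin{thebibliography}{CEGGPS}

\bibitem[BC]{BC} J.~Bergdall and P.~Chojecki, \emph{Ordinary representations and companion points for $U(3)$ in the indecomposable case}, preprint (2014).

\bibitem[BGK]{BGK} B.~Bhatt, T.~Gee and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

\bibitem[BH]{BH} C.~Breuil and F.~Herzig, \emph{Ordinary representations of $G(\Qp)$ and fundamental algebraic representations}, Duke Math. J. 164 (2015).

\bibitem[BHHMS]{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra and B.~Schraen, \emph{Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$}, Mem. Amer. Math. Soc.

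\bibitem[BHS]{BHS} C.~Breuil, E.~Hellmann and B.~Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).

\bibitem[Bum]{Bump} D.~Bump, \emph{Automorphic forms and representations}, Cambridge Univ. Press, 1997.

\bibitem[CEGGPS]{CEGGPS} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v{s}k\=unas and S.~W.~Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).

\bibitem[DEG]{DEG} A.~Dotto, M.~Emerton and T.~Gee, \emph{A categorical $p$-adic Langlands correspondence for $\GL_2(\Qp)$}, arXiv:2603.26887.

\bibitem[DPS]{DPS} G.~Dospinescu, V.~Pa\v{s}k\=unas and B.~Schraen, \emph{Infinitesimal characters in arithmetic families of automorphic forms}, arXiv preprint (2020).

\bibitem[Dyc]{Dyc} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).

\bibitem[Em1]{EmJac} M.~Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).

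\bibitem[Em2]{EmOrd} M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque 331 (2010).

\bibitem[EGH]{EGH} M.~Emerton, T.~Gee and E.~Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.

\bibitem[FT]{FT} D.~Freed and C.~Teleman, \emph{Dirac families for loop groups as matrix factorizations}, C. R. Math. Acad. Sci. Paris 353 (2015).

\bibitem[GG]{GG} T.~Gee and D.~Geraghty, \emph{Companion forms for unitary and symplectic groups}, Duke Math. J. 161 (2012).

\bibitem[Ger]{Ger} D.~Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).

\bibitem[Hau]{Hau} J.~Hauseux, \emph{Extensions entre s\'eries principales $p$-adiques et modulo $p$ de $G(F)$}, J. Inst. Math. Jussieu 15 (2016).

\bibitem[HV]{HV} G.~Henniart and M.-F.~Vign\'eras, \emph{Comparison of compact induction with parabolic induction}, Pacific J. Math. 260 (2012).

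\bibitem[Her]{Her} F.~Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. 186 (2011).

\bibitem[Hey]{Hey} C.~Heyer, \emph{The left adjoint of derived parabolic induction}, Math. Z. 305 (2023).

\bibitem[HP]{HP} J.-S.~Huang and P.~Pand\v{z}i\'c, \emph{Dirac operators in representation theory}, Birkh\"auser, 2006.

\bibitem[Kos]{Kos} B.~Kostant, \emph{A cubic Dirac operator and the emergence of Euler number multiplets of representations for equal rank subgroups}, Duke Math. J. 100 (1999).

\bibitem[Lee]{Lee} H.~Lee, \emph{Spectral mod $p$ Satake isomorphism for $\GL_n$}, arXiv preprint (2024).

\bibitem[LLHLM]{LLHLM} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem[Mei]{Mei} E.~Meinrenken, \emph{Clifford algebras and Lie theory}, Springer, 2013.

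\bibitem[Pan]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).

\bibitem[ST]{ST} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem[Sen]{Sen} S.~Sen, \emph{The analytic variation of $p$-adic Hodge structure}, Ann. of Math. 127 (1988).

\end{thebibliography}
\end{document}
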